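# Free boundary regularity for the fully nonlinear no-sign obstacle problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be convex and uniformly elliptic, not necessarily differentiable. We study $F(D^2u)=\chi_{\{\nabla u\ne0\}}$ with no sign, density or thickness assumption. We prove that global solutions of quadratic growth are convex or quadratic polynomials, and that Caffarelli's dichotomy holds at every free boundary point. This settles the problem left open by Figalli and Shahgholian. We also prove uniqueness of blow-ups at singular points, with a rate, and stratify the singular set. For nonnegative solutions this removes the differentiability assumption on $F$ from a theorem of Savin and Yu.

## 1. Introduction

Let $n\ge2$, and let $\mathcal M^\pm$ be the Pucci operators with constants $0<\lambda\le\Lambda$. Call an operator $G$ on symmetric matrices *admissible* if it is convex and
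$$\mathcal M^-(X-Y)\le G(X)-G(Y)\le \mathcal M^+(X-Y).$$
Throughout, $F$ is admissible and $F(0)=0$. A *solution* is a function $u\in W^{2,n}_{\rm loc}$ with
$$F(D^2u)=\chi_{\Omega}\quad\text{a.e.},\qquad \Omega=\{\nabla u\neq0\}.\tag{1}$$
This is the superconductivity problem. It contains the no-sign obstacle problem $F(D^2u)=\chi_{\{u\ne0\}}$, and hence the classical one, because $\nabla u=0$ a.e. on $\{u=0\}$ and $D^2u=0$ a.e. on $\{\nabla u=0\}$.

By [FS, Theorem 1.2], a bounded solution in $B_1$ satisfies $|D^2u|\le C(n,\lambda,\Lambda,\|u\|_\infty)$ in $B_{1/2}$. We therefore assume $|D^2u|\le M$. Constants depending only on $n,\lambda,\Lambda,M$ are called *universal*.

A *blow-up* at $x_0\in\partial\Omega$ is a limit of $r^{-2}(u(x_0+rx)-u(x_0))$ along a sequence $r\to0$. A *half-space solution* is $\frac\beta2((x\cdot e)^+)^2$ with $|e|=1$ and $F(\beta e\otimes e)=1$. We write $\operatorname{MD}(E)$ for the least width of a slab containing $E$.

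### Previous results

* For $F=\Delta$ the theory is due to Caffarelli [C1, C2] when $u\ge0$. Without a sign condition it is due to Caffarelli–Karp–Shahgholian [CKS] and Caffarelli–Salazar–Shahgholian [CSS], using monotonicity formulas. See [PSU, JS] for the singular set.
* For convex $F$ and $u\ge0$, Lee [L] treated regular points. Savin and Yu [SY1] proved uniqueness of singular blow-ups and stratification for $F\in C^{1,\alpha}$, and refined this in [SY2]. They state that "the hypothesis that $F\in C^1$ is essential in our analysis". This excludes $\mathcal M^+$ and maxima of finitely many linear operators. The recent papers [CL, Z] also assume $u\geq0$ and $F$ differentiable.
* For convex $F$ without a sign condition, Lee and Shahgholian [LS] obtained partial results. Figalli and Shahgholian [FS] proved that the free boundary is $C^1$ if the coincidence set is thick at *all* small scales around *all* nearby free boundary points. For (1) they also require $F\in C^1$. They write that "a complete regularity of the free boundary still remains open due to lack of new technique to classify global solutions". The extensions [IM, PS] keep the uniform thickness assumption.

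### New results

**Theorem 1.** A solution in $\mathbb R^n$ with $|u|\le C(1+|x|^2)$ is convex or is a quadratic polynomial.

**Theorem 2.** Let $u$ be a solution in $B_1$. Every $x_0\in\partial\Omega\cap B_1$ is of exactly one of the following types.

* *Regular:* some blow-up is a half-space solution. Then, near $x_0$, we have $u\ge u(x_0)$ and $\Omega=\{u>u(x_0)\}$, and $\partial\Omega$ is a $C^1$ hypersurface of regular points.
* *Singular:* every blow-up is a quadratic form $p$ with $F(D^2p)=1$.

Moreover, for each $\delta>0$ there are $r_\delta,c_\delta>0$, depending only on $\delta,n,\lambda,\Lambda,M$, with the following property. If $x_0\in\partial\Omega\cap B_{1/2}$ and $\operatorname{MD}(B_r(x_0)\setminus\Omega)\ge\delta r$ for a single $r\le r_\delta$, then $x_0$ is regular and the above description holds in $B_{c_\delta r}(x_0)$.

Near a regular point, $u-u(x_0)$ thus solves the classical obstacle problem, and the known higher regularity results apply.

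**Theorem 3.** Let $u$ be a solution in $B_1$. There are universal $C,\kappa>0$ such that at each singular point $x_0\in B_{1/2}$ the blow-up $p_{x_0}$ is unique and
$$\sup_{B_r}|u(x_0+\cdot)-u(x_0)-p_{x_0}|\le Cr^2|\log r|^{-\kappa}\qquad(0<r<1/8).\tag{2}$$
If $D^2p_{x_0}$ has rank one, the right side can be replaced by $Cr^{2+\kappa}$. The form $p_{x_0}$ is convex unless $F(D^2u)=1$ in a full neighbourhood of $x_0$.

The set $\Sigma_j$ of singular points with $\dim\ker D^2p_{x_0}=j$ is locally contained in a $j$-dimensional $C^{1,\log^\kappa}$ manifold. The set $\Sigma_{n-1}$ is locally contained in a $C^{1,\kappa}$ hypersurface.

### Method

We start from the idea of Pimentel and Santos [PS] for a free transmission problem. They replace the discontinuous equation by a *pair of viscosity inequalities that hold across the unknown interface*. Following [CKS], they then blow up at well-chosen scales, normalising by the sup norm. They apply this to $u$ itself and need the negative phase to be small.

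We apply it to $u-q$, where $q$ is a quadratic polynomial with $F(D^2q)=1$. If $q$ is not convex, then $D^2(u-q)=-D^2q$ has a positive eigenvalue on the coincidence set. The resulting pair of inequalities has no source term, and this yields an $\varepsilon$-regularity theorem that replaces the monotonicity formula. A second normalised blow-up handles singular points.

## 2. Preliminaries

We use the standard viscosity theory of [CC]: comparison, stability, the strong maximum principle, Harnack's inequality and the Dirichlet problem in balls. We also use the following facts, where $G$ is admissible and $A\geq 0$.

**(H)** [CC, Theorem 4.8] There is $p_0>0$ with these properties. If $w\ge0$ and $\mathcal M^-(D^2w)\le A$ in $B_1$, then $\|w\|_{L^{p_0}(B_{3/4})}\le C(\inf_{B_{1/2}}w+A)$. If $\mathcal M^+(D^2w)\ge-A$ in $B_1$, then $\sup_{B_{1/2}}w\le C(\|w^+\|_{L^{p_0}(B_{3/4})}+A)$.

**(EK)** [CC, Theorem 6.6] There is $\alpha_0\in(0,1)$ such that $G(D^2w)=0$ in $B_1$ implies $\|w\|_{C^{2,\alpha_0}(B_{1/2})}\le C(\|w\|_\infty+|G(0)|)$. If $F(D^2h)=F(D^2q)=1$ and $q$ is quadratic, this applies to $w=h-q$ with $G(0)=0$.

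**(B)** [SS] If $G(D^2w)=0$ in a half-ball $B_1^+$ and $w$ vanishes continuously on the flat boundary, then $w$ is $C^1$ up to that boundary, and $|\nabla w|\le C(\|w\|_\infty+|G(0)|)$ in $B_{1/2}^+$.

By Bony's maximum principle [B], a continuous degenerate elliptic inequality that holds a.e. for a $C^{1,1}$ function holds in the viscosity sense.

**Nondegeneracy and compactness.** As in [FS, Lemma 3.1],
$$\max_{\partial B_r(x_0)}u\ge u(x_0)+\frac{r^2}{4n\Lambda}\qquad\text{for }x_0\in\overline\Omega.\tag{3}$$
Indeed, for $x_0\in\Omega$, an interior maximum of $u-|x-x_0|^2/(4n\Lambda)$ would lie in $\Omega$ and give $F(D^2u)\le\frac12$ there.

By (3) and $|D^2u|\le M$, the set $B_r(x_0)\cap\Omega$ contains a ball of radius $cr$. Hence $|\partial\Omega|=0$. Put
$$K=K(u)=\overline{\operatorname{int}\{\nabla u=0\}}.$$
Then $\partial K=K\cap\partial\Omega$, and $D^2u=0$ a.e. on $K$. Off $K$, the function $u$ is a $C^{2,\alpha_0}$ solution of $F(D^2u)=1$. Everywhere, $F(D^2u)\le1$.

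Suppose solutions $u_k$, for operators $F_k\to F$, converge in $C^1_{\rm loc}$ to $u$. Then $u$ is a solution for $F$, by stability on $\{\nabla u\neq0\}$. By (3), limits of points of $\partial\Omega(u_k)$ lie in $\partial\Omega(u)$, and $\nabla u_k$ eventually vanishes on each compact subset of $\operatorname{int}\{\nabla u=0\}$. We pass to subsequences without comment.

**Lemma 2.1.** Let $e\in\mathbb R^n$, $a\ge0$ and $F(D^2h)=1$. Off $K$, in the viscosity sense,
$$\mathcal M^-\big(D^2(u_e-au)\big)\le-a,\qquad \mathcal M^-\big(D^2(u_{ee}-a(u-h))\big)\le0 .$$

*Proof.* Fix $x\notin K$ and a subgradient $A$ of $F$ at $D^2u(x)$, so that $\lambda I\le A\le\Lambda I$. By convexity,
$$A:D^2u(x)\ge1,\qquad A:D^2(h-u)(x)\le0,\qquad A:\big(D^2u(x\pm te)-D^2u(x)\big)\le0$$
for small $t$. This proves the inequalities with difference quotients in place of $u_e$ and $u_{ee}$. Let $t\downarrow0$. ∎

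**Lemma 2.2.** Let $R=(x_1^2+x_n^2)^{1/2}$ and $\tau\in(0,1]$. There is $\gamma(\tau)\in(0,1)$, depending also on $n,\lambda,\Lambda$, with the following property. Let $S\subset\{x_1\le-\tau R\}$ be closed, and let $W>0$ satisfy $\mathcal M^-(D^2W)\le0$ in $B_\sigma\setminus S$. Then $W(te_1)\ge ct^{1-\gamma(\tau)}$ for some $c>0$ and all small $t>0$.

*Proof.* We have $\mathcal M^-\big(D^2[R^{-\gamma}(x_1+\tau R)]\big)\ge(\lambda\tau-C\gamma)R^{-1-\gamma}$. So for small $\gamma,c'>0$, the function
$$\psi=R^{-\gamma}(x_1+\tau R)-c'|x|^2$$
satisfies $\mathcal M^-(D^2\psi)>0$ where $0<R<1$. Also $\psi\le-c'|x|^2$ on $S\cup\{R=0\}$. After decreasing $\sigma$, $W$ has a positive minimum on $\partial B_\sigma\cap\{\psi\ge0\}$. Comparison in $B_\sigma\cap\{\psi>0\}$ gives $W\ge c\psi$ there. ∎

## 3. Solutions close to a saddle have no coincidence set

**Proposition 3.1.** There is $\varepsilon_0=\varepsilon_0(n,\lambda,\Lambda)>0$ with the following property. Let $u$ be a solution in $B_r$. Let $q$ be a quadratic polynomial with $F(D^2q)=1$ and $\lambda_{\min}(D^2q)\le-\delta<0$. If $|u-q|\le\varepsilon_0\delta r^2$ in $B_r$, then $K\cap B_{r/2}=\emptyset$.

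Let $\mathcal A(T)$ be the class of $w\in C^{1,1}(B_1)$ such that, for some admissible $G$ with $G(0)=0$,
$$G(D^2w)\le0,\qquad \max\{G(D^2w),\ \lambda_{\max}(D^2w)-T\}\ge0\qquad\text{a.e.}\tag{4}$$
Both inequalities also hold in the viscosity sense. If $w\in\mathcal A(T)$, $a>0$ and $B_r(x_0)\subset B_1$, then $w(x_0+rx)/a\in\mathcal A(Tr^2/a)$. The next two lemmas are in the spirit of Savin's small perturbation theorem [S].

**Lemma 3.2.** There is $\sigma=\sigma(n,\lambda,\Lambda)>0$ such that $w\in\mathcal A(200n)$ and $0\le w\le1$ imply $\operatorname{osc}_{B_{1/4}}w\le1-\sigma$.

*Proof.* For $x\in B_{1/2}$ put
$$\bar w(x)=\max_{y\in\overline B_{3/4}}\{w(y)-100|x-y|^2\}.$$
Then $w\le\bar w\le1$, and every maximiser satisfies $|x-y|\le1/10$.

Suppose $\varphi$ touches $\bar w$ from above at $x$. Then $D^2\varphi(x)\ge-200I$, and a translate of $\varphi$ touches $w$ from above. By (4), either $G(D^2\varphi(x))\ge0$ or $\lambda_{\max}(D^2\varphi(x))\ge200n$. In both cases $\mathcal M^+(D^2\varphi(x))\ge0$. Thus $\mathcal M^+(D^2\bar w)\ge0$ in $B_{1/2}$.

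Let $E=\{\bar w>1/2\}\cap B_{1/2}$, and let $Y$ be the set of maximisers for points of $E$. Then $Y\subset\{w>1/2\}\cap B_{3/4}$, and $E$ is the image of $Y$ under the Lipschitz map $y\mapsto y-\nabla w(y)/200$. At a.e. point of $Y$ we have $D^2w\le200I$. So (4) gives $G(D^2w)=0$ there, and hence $|D^2w|\le C(n,\lambda,\Lambda)$. By the area formula,
$$|E|\le C\,|\{w>1/2\}\cap B_{3/4}|.$$
If $|E|\ge\frac12|B_{1/4}|$, then (H) for $w$ gives $w\ge\sigma$ in $B_{1/4}$. Otherwise (H) for $1-\bar w$ gives $w\le1-\sigma$ in $B_{1/4}$. ∎

**Lemma 3.3.** There are $T_0,C_0$ and $\rho\in(0,1/2)$, depending on $n,\lambda,\Lambda$, with the following property. If $w$ satisfies (4) with $T\ge T_0$ and $|w|\le1$, then some quadratic polynomial $Q$ satisfies
$$G(D^2Q)=0,\qquad |D^2Q|\le C_0,\qquad |w-Q|\le\rho^2/2\ \text{ in }B_\rho.$$

*Proof.* Take any sequence $w_k,G_k$ as in the statement with $T_k\to\infty$. For each fixed $j$ and all large $k$, iterating Lemma 3.2 gives
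$$\operatorname{osc}_{B_{4^{-j}/2}(x)}w_k\le2(1-\sigma)^j\qquad\text{for all }x\in B_{1/2}.$$
So a subsequence converges uniformly in $B_{1/2}$ to a continuous $w$, and $G_k\to G$. A fixed test function has Hessian smaller than $T_k$ for large $k$. Hence $G(D^2w)=0$ in the viscosity sense.

By (EK), the second-order Taylor polynomial $Q$ of $w$ at $0$ satisfies $G(D^2Q)=0$, $|D^2Q|\le C_0-1$ and $|w-Q|\le\rho^2/4$ in $B_\rho$, with $C_0,\rho$ depending only on $n,\lambda,\Lambda$. Choose $t_k\to0$ with $G_k(D^2Q+2t_kI)=0$. Then $Q+t_k|x|^2$ works for $w_k$ when $k$ is large. The lemma follows by contradiction. ∎

*Proof of Proposition 3.1.* We may take $r=1$. Let $T=\max\{T_0,2C_0,5\}$ and $\varepsilon_0=1/(4T)$. Suppose $\nabla u$ vanishes near some $y\in B_{1/2}$, and set
$$w_0(x)=\frac{(u-q)(y+x/2)}{\varepsilon_0\delta}.$$
Then $|w_0|\le1$. Almost everywhere, either $F(D^2u)=1$ or $D^2u=0$. So $w_0$ satisfies (4) with $G(X)=\big(F(D^2q+4\varepsilon_0\delta X)-1\big)/(4\varepsilon_0\delta)$.

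Define $w_{j+1}(x)=2\rho^{-2}(w_j-Q_j)(\rho x)$, where $Q_j$ is given by Lemma 3.3 for $w_j$. Since $2(T-C_0)\ge T$, induction gives $w_j\in\mathcal A(T)$ and $|w_j|\le1$. It also gives $\lambda_{\max}(D^2w_j(0))\ge T$.

Now $w_0$ is a quadratic polynomial near $0$, so for large $j$ the function $w_j$ is a quadratic polynomial on all of $B_1$. Then $|w_j|\le1$ forces $|D^2w_j|\le4<T$, a contradiction. ∎

## 4. Convexity

*Proof of Theorem 1.* The rescaled $C^{1,1}$ estimate gives $|D^2u|\le M$ in $\mathbb R^n$. If $K=\emptyset$, then (EK) on large balls shows that $u$ is a quadratic polynomial. So suppose that $K\ne\emptyset$ and
$$m:=-\operatorname*{ess\,inf}\lambda_{\min}(D^2u)>0 .$$
We rescale along a minimising sequence, as in [CKS, FS]. Choose $x_k\notin K$ and unit vectors $e^k\to e$ with $u_{e^ke^k}(x_k)\to-m$. Let $y_k\in K$ be nearest to $x_k$, let $d_k=|x_k-y_k|$, and put
$$u_k(x)=d_k^{-2}\big(u(y_k+d_kx)-u(y_k)\big).$$
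Then $0\in K(u_k)$. Along a subsequence, $(x_k-y_k)/d_k\to\xi$ and $u_k\to v$, a global solution with $D^2v\ge-mI$. The convergence is in $C^2$ near $\xi$. So $\xi\notin K(v)$ and $v_{ee}(\xi)=-m$.

Let $U$ be the component of $\mathbb R^n\setminus K(v)$ containing $\xi$. By Lemma 2.1 and the strong maximum principle, $v_{ee}=-m$ in $U$. Since $D^2v+mI\ge0$, we get $D^2v\,e=-me$ in $U$. Thus $v_e=-m(x\cdot e-a)$ in $U$ for some $a$, and $\partial U\subset H:=\{x\cdot e=a\}$. Therefore $U$ contains each open side of $H$ that it meets.

If $U$ is just one side, then $\nabla v=0$ on $H$. Integrating along $e$ gives $D^2v=-m\,e\otimes e$ in $U$, which contradicts $F(D^2v)=1$. So $K(v)\subset H$, that is, $K(v)=\emptyset$.

Hence $v$ is a quadratic polynomial with $F(D^2v)=1$ and $\lambda_{\min}(D^2v)=-m$. Proposition 3.1 gives $0\notin K(u_k)$ for large $k$, a contradiction. ∎

**Corollary 4.1.** If $u$ is a solution near $y\in K$, then $D^2u\ge-o(1)I$ a.e. in $B_r(y)$ as $r\to0$.

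*Proof.* Otherwise there are $x_k\to y$ with $x_k\notin K$ and $\lambda_{\min}(D^2u(x_k))\le-\delta<0$. Rescale as above; now $d_k\to0$. The limit is a nonconvex global solution, hence a nonconvex quadratic polynomial by Theorem 1. Since $0\in K(u_k)$, this contradicts Proposition 3.1. ∎

We next make this quantitative. The comparison in part (a) is modelled on [SY1].

**Lemma 4.2.** Let $u$ be a solution near $\overline B_1$ with $D^2u\ge-mI$ in $B_1$, where $m>0$. Let $F(D^2h)=1$ in $B_1$ and $h=u$ on $\partial B_1$. Put $z=u-h\ge0$ and $\theta=\sup_{B_1}z$.

(a) If $\theta>0$, then $D^2u\ge-m(1-z/\theta)I$ a.e. in $B_1$.

(b) Suppose $0\in\partial K$, $N\geq1$, and $\|u-p\|_{C^1(B_1)}\le Nm$ for a quadratic polynomial $p$ with $F(D^2p)=1$. Then $D^2u\ge-m(1-cN^{-b})I$ a.e. in $B_{1/2}$, with $c,b>0$ universal.

*Proof.* Fix a unit vector $e$. Put $f=1+\min\{u_{ee},0\}/m$ off $K$, and $f=1$ on $K$. Then $0\le f\le1$, and $f$ is continuous by Corollary 4.1. Moreover $\mathcal M^-(D^2f)\le0$ in $B_1$. Off $K$ this follows from Lemma 2.1, and on $K$ it holds because $f$ attains its maximum there.

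(a) By Lemma 2.1, $1+u_{ee}/m-z/\theta$ is a supersolution in $B_1\setminus K$. Its lower limits on $\partial B_1$ and on $\partial K$ are nonnegative. Hence $f\ge z/\theta$ in $B_1$, which is (a).

(b) Here $\theta>0$, since $0\in K$. By comparison, $|h-p|\le Nm$, so $\theta\le2Nm$. Let $q$ be the second-order Taylor polynomial of $h$ at $0$. By (EK),
$$|\nabla z|\le CNm,\qquad |h-q|\le CNm|x|^{2+\alpha_0}\qquad\text{in }B_{1/2}.$$
Let $c_1$ be a small universal constant, fixed below. Choose $r=cN^{-1/\alpha_0}\le1/8$ so that $|h-q|\le c_1mr^2$ in $B_r$.

If $z\ge c_1mr^2$ somewhere in $B_r$, then $f\ge z/\theta\ge cr^2/N$ on a ball of radius $cr^2/N$ in $B_{1/2}$.

Otherwise $|u-q|\le2c_1mr^2$ in $B_r$. Since $0\in K$, Proposition 3.1 gives $D^2q\ge-(2c_1m/\varepsilon_0)I$. The set $B_r\cap\Omega$ contains a ball of radius $cr$. On the concentric ball of half that radius, (EK) gives $|D^2u-D^2q|\le Cc_1m$, with $C$ independent of $c_1$. For $c_1$ small, $f\ge1/2$ on that ball.

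In both cases (H) gives $f\ge cN^{-b}$ in $B_{1/2}$. ∎

**Corollary 4.3.** Let $u$ be a solution in $B_4$ and $y\in\partial K\cap B_1$. Then $D^2u\ge-C(1+|\log r|)^{-1/b}I$ in $B_r(y)$ for $r\le2$.

*Proof.* Let $m(r)\le M$ be the least $m\ge0$ with $D^2u\ge-mI$ in $B_r(y)$. Rescale $u-u(y)$ and apply Lemma 4.2(b), with $p$ a multiple of $|x|^2$ and $N=C/m(r)$. This gives $m(r/2)\le m(r)(1-c\,m(r)^b)$. So $m^{-b}$ increases by at least a universal amount at each dyadic step, as long as $m>0$. ∎

## 5. Regular points

**Lemma 5.1.** Let $v$ be a global solution with bounded Hessian, $0\in\partial\Omega(v)$ and $v(0)=0$. Then either $v$ is a quadratic form with $F(D^2v)=1$, or its blow-ups at $0$ are half-space solutions.

*Proof.* If $K(v)=\emptyset$, the first alternative holds. Otherwise $v$ is convex by Theorem 1, and $K(v)=\{v=0\}$ is convex with nonempty interior. The rest of the argument is classical [L, FS].

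Let $v_0$ be a blow-up of $v$, and let $S\neq\mathbb R^n$ be the tangent cone of $K(v)$ at $0$. Clearly $S\subset\{v_0=0\}$. By (3), the interior of the convex set $\{v_0=0\}$ lies in $S$. So $\{v_0=0\}=S$.

Take $e$ with $-e\in\operatorname{int}S$. By convexity, $W=\partial_ev_0>0$ off $S$. If $S$ is not a half-space, then after a rotation $S\subset\{x_1\le-\tau R\}$ for some $\tau>0$. Lemmas 2.1 and 2.2 then contradict $|W(x)|\le C|x|$.

So $S$ is a half-space. A convex function vanishing on a half-space depends only on the normal variable. Hence $v_0$ is a half-space solution. ∎

The next lemma is a version of Caffarelli's directional monotonicity argument [C2]. We add a linear term to the usual barrier, because $u$ may take different values on different components of $K$.

**Lemma 5.2.** For each $s\in(0,1/2]$ there is $\varepsilon=\varepsilon(s,n,\lambda,\Lambda)>0$ with the following property. Let $u$ be a solution with $\|u-\frac\beta2(x_n^+)^2\|_{C^1(B_1)}\le\varepsilon$ for some $\beta\in[1/\Lambda,1/\lambda]$. Then there is a constant $c_*$ such that
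$$u_e\ge s(u-c_*)\ge0\quad\text{in }B_{1/4},\qquad\text{whenever }|e|=1,\ e\cdot e_n\ge s .$$

*Proof.* Put $\sigma=s/32$. For small $\varepsilon$, (3) shows that $u$ equals a constant $c_*$ on $B_{7/8}\cap\{x_n\le-\sigma\}$, with $|c_*|\le\varepsilon$. Subtract this constant. The function $g=u_e/s-u$ then satisfies $g\ge\frac\beta2x_n^+-3\varepsilon/s$. So for small $\varepsilon$,
$$\{g<0\}\cap B_{7/8}\subset\{|x_n|\le\sigma\}.$$

Suppose $g(x_0)<0$ for some $x_0\in B_{1/2}$. Let $\pi$ be the orthogonal projection onto $e^\perp$, let $0<\eta<|g(x_0)|$, and set
$$w(x)=g(x)+\frac{|\pi(x-x_0)|^2}{4n\Lambda}+\eta\,e\cdot(x-x_0).$$
If $x\in\partial B_{1/4}(x_0)$ and $g(x)<0$, then $|(x-x_0)_n|\le s/16$. Since $e\cdot e_n\geq s$, this forces $|\pi(x-x_0)|\ge s/16$. Hence, for small $\varepsilon$, $w\ge-\eta/4>w(x_0)$ on $\partial B_{1/4}(x_0)$. So $w$ has an interior minimum point $x_*$.

If $x_*\notin K$, this contradicts $\mathcal M^-(D^2g)\le-1$. If $x_*\in K$, then $\nabla u(x_*)=0$, and Corollary 4.1 gives $u_e(x_*-te)\le o(t)$. Then $w(x_*-te)\le w(x_*)-\eta t+o(t)$, again a contradiction.

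Thus $u_e\ge su$ in $B_{1/2}$. Taking $e=e_n$ and integrating upwards from $\{x_n=-\sigma\}$ gives $u\ge0$ in $B_{1/4}$. ∎

*Proof of Theorem 2.* A blow-up at $0$ of a blow-up at $x_0$ is again a blow-up at $x_0$. So Lemma 5.1 gives the dichotomy.

Suppose the conclusion of Lemma 5.2 holds. Then $\Omega=\{u>c_*\}$ in $B_{1/4}$, and $\Omega$ is locally the region above a Lipschitz graph with constant at most $2s$. At any $y\in\partial\Omega\cap B_{1/4}$, all blow-ups vanish on an open cone, so $y$ is regular.

Lemma 5.2 therefore applies, for every $s$, to a suitable rescaling at $y$. So near each such $y$, the set $\partial\Omega$ is a graph whose Lipschitz constant tends to $0$ as the neighbourhood shrinks. Hence $\partial\Omega\cap B_{1/4}$ is $C^1$. This proves the description of regular points.

The same reasoning gives the following alternative. Let $u_k$ be solutions for $F_k\to F$ in balls exhausting $\mathbb R^n$, with $0\in\partial\Omega(u_k)$, $u_k(0)=0$ and $u_k\to v$.

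> **(A)** Either $v$ is a quadratic form with $F(D^2v)=1$, or, for all large $k$, the point $0$ is regular for $u_k$ and the description in Theorem 2 holds in a ball independent of $k$.

Indeed, in the second case of Lemma 5.1, a fixed rescaling and rotation of $u_k$ satisfies the hypothesis of Lemma 5.2 with $s=1/2$, for all large $k$.

Finally, suppose the quantitative statement fails for some $\delta$, with $r_\delta=c_\delta=1/k$ for every large $k$. Rescale the counterexamples so that $\operatorname{MD}(B_1\cap\{\nabla u_k=0\})\ge\delta$. The critical set of a nonzero quadratic form lies in a hyperplane, so the first case of (A) is impossible. The second case contradicts the choice of $u_k$. ∎

## 6. A removability lemma

Fix
$$\alpha=\tfrac14\min\{\alpha_0,\ \gamma(1),\ \lambda/\Lambda\}.$$
When $F$ is not differentiable, the linearised problem at a singular point is still nonlinear, and sets of codimension two need not be removable for it. The next lemma is our substitute for the linear theory used in [SY1]. The use of a sublinear barrier in Case 2 follows [RS].

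**Lemma 6.1.** Let $G$ be admissible, let $L\ne\mathbb R^n$ be a linear subspace, and let $v\in C(\mathbb R^n)$. Assume:

1. $v$ is convex on every line parallel to $L$, and $v\ge0$ on $L$;
2. $|v(x)|\le C|x|^{2-\alpha}$ near $0$;
3. $G(D^2v)\le0$ in $\mathbb R^n$, with equality off $S:=L\cap\{v=0\}$.

Then $G(D^2v)=0$ in $\mathbb R^n$.

*Proof.* The set $S$ is closed and convex, and contains $0$. Let $v-\varphi$ have a strict local maximum at $x_0$, with $\varphi\in C^2$. We must show $G(D^2\varphi(x_0))\ge0$.

**Case 1: $\dim S\le n-2$.** For $y\in L$ and $0<t<1$, assumption 1 gives
$$v(ty+z)\le t\,v(y+z)+(1-t)v(z).\tag{5}$$
Taking $t=|z|$ and using assumption 2, we get $v(y+z)\ge-C_y|z|^{1-\alpha}$ for small $z$. Since $v=0$ on $S$ and $v$ is $C^2$ off $S$, at every point $x$ we have
$$v(x+z)-v(x)\ge-C_x|z|^{1-\alpha}\qquad\text{for small }z.\tag{6}$$

Let $L'\supset S$ be a subspace of codimension two, and put $\psi=\operatorname{dist}(\cdot,L')^{1-2\alpha}$. Since $2\alpha\Lambda\le\lambda$, we have $\mathcal M^-(D^2\psi)\ge0$ off $L'$. As $\eta\downarrow0$, the function $v-\varphi+\eta\psi$ has local maximum points $x_\eta\to x_0$. By (6), $x_\eta\notin L'$. At $x_\eta$, therefore,
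$$0=G(D^2v)\le G(D^2\varphi-\eta D^2\psi)\le G(D^2\varphi).$$
Let $\eta\to0$.

**Case 2: $\dim S=n-1$.** Take $L=\{x_n=0\}$, and let $S^\circ$ be the relative interior of $S$. By (B), $v$ is $C^1$ up to $S^\circ$ from each side. Define on $S^\circ$
$$a_\pm(y)=\lim_{t\downarrow0}\frac{v(y\pm te_n)}t,\qquad a=a_++a_- .$$
These functions are convex. Also $a\le0$. Otherwise, for a suitable $b$, the functions $bx_n+Nx_n^2$ would touch $v$ from below for every $N$, contradicting assumption 3.

For $y\in S^\circ$, the set $S$ contains a relative ball of radius $c_ys$ about $sy$. So (B) and assumption 2 give
$$|a(sy)|\le C_ys^{1-\alpha}\qquad\text{for small }s>0.\tag{7}$$

*We claim that $a\equiv0$.* If $0\in S^\circ$, then $a(0)=0$ by (7), and the claim follows because $a$ is convex and nonpositive. Otherwise we may assume $S\subset\{x_n=0,\ x_1\le0\}$.

Suppose $a(y)<0$. By (7) we can fix $s\in(0,1)$ with $a(sy)>a(y)$. For $x\notin S$ near $0$, convexity of $t\mapsto v(x+ty)$ gives
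$$-y\cdot\nabla v(x)\ \ge\ \frac{v(x+sy)-v(x+y)}{1-s}=(b_\pm+o(1))|x_n|\qquad\text{as }x\to0 .$$
Here $\pm$ is the sign of $x_n$, and $b_\pm=(a_\pm(sy)-a_\pm(y))/(1-s)$. Since $b_++b_->0$, there are $c,\sigma>0$ with
$$W:=-y\cdot\nabla v-\tfrac12(b_+-b_-)x_n\ \ge\ c|x_n|\qquad\text{in }B_\sigma\setminus S.$$

As in Lemma 2.1, $\mathcal M^-(D^2W)\le0$ off $S$. So $W>0$ in $B_\sigma\setminus S$ by the strong maximum principle, and Lemma 2.2 gives $W(te_1)\ge ct^{1-\gamma(1)}$. But (EK) in $B_t(te_1)$ and assumption 2 give $|W(te_1)|\le Ct^{1-\alpha}$. Since $\alpha<\gamma(1)$, this is a contradiction, and the claim follows.

Now put $\Phi_t(y)=v(y+te_n)+v(y-te_n)-2v(y)$ for $y\in L$. On $S^\circ$ and on $L\setminus S$ we have $\Phi_t=o(t)$ pointwise. For $y\in S\setminus S^\circ$, pick $y_0\in S^\circ$. By convexity,
$$\Phi_t(y)\ge2\Phi_t\big(\tfrac{y+y_0}2\big)-\Phi_t(y_0)=o(t).$$
So for $\eta>0$, the function $v-\varphi+\eta|x_n|$ has no local maximum on $L$. We conclude as in Case 1, with $\psi=|x_n|$. ∎

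## 7. Singular points

We prove Theorem 3. After translating and rescaling, $u$ is a solution in $B_4$, the origin is singular, and $u(0)=0$. Write $u_r(x)=u(rx)/r^2$ and $\|\cdot\|=\|\cdot\|_{L^\infty(B_1)}$. For $0<r\le1$ define
$$\mathcal E(r)=\min\{\|u_r-p\|:\ p\text{ a quadratic form},\ F(D^2p)=1\},$$
$$m(r)=\min\{m\ge0:\ D^2u\ge-mI\text{ a.e. in }B_r\},$$
$$\omega(r)=\max\Big\{r^\alpha,\ \sup_{r\le s\le1}(r/s)^\alpha m(s)\Big\}.$$
The function $\mathcal E$ is continuous and universally bounded. We have $m\le\omega$, the function $\omega$ is nondecreasing, and $\omega(r)/r^\alpha$ is nonincreasing. Also
$$\omega(r')\le\max\{m(r),\ (r'/r)^\alpha\omega(r)\}\qquad\text{for }r'\le r.\tag{8}$$

### Step 1. The excess satisfies $\mathcal E(r)\le C\omega(r)$, with $C$ universal

*Choice of scale.* Suppose not. Then there are solutions as above, for operators $F_k$, and radii $r_k$ with $\mathcal E(r_k)\ge k\,\omega(r_k)$. We suppress the index $k$ in $u,\mathcal E,m,\omega$.

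Write $\langle t\rangle=\max\{t,1/t\}$. Let $s_k$ maximise $\mathcal E(s)\langle s/r_k\rangle^{-\alpha}$ on $(0,1]$, and put $\varepsilon_k=\mathcal E(s_k)$ and $U_k=u_{s_k}$. Then
$$\varepsilon_k\ge k\,\omega(s_k),\qquad \mathcal E(ts_k)\le\langle t\rangle^\alpha\varepsilon_k\quad\text{for }0<t\le1/s_k.\tag{9}$$
The first inequality gives $s_k\to0$. Since $0$ is singular, (A) gives $\varepsilon_k\to0$.

The first inequality also gives $D^2U_k\ge-o(\varepsilon_k)I$ on each fixed ball. Comparing $U_k$ with its tangent planes at $0$ and at points of $K_k:=K(U_k)$, we get on each fixed ball
$$U_k\ge-o(\varepsilon_k),\qquad\text{and}\qquad U_k\le o(\varepsilon_k)\ \text{ on }K_k.\tag{10}$$

Let $p_k$ attain $\mathcal E(s_k)$. By (9), minimisers at scales $ts_k$ and $t's_k$, with $t/t'\in[1/2,2]$, differ by at most $C\langle t\rangle^\alpha\varepsilon_k$. Summing over dyadic scales,
$$|U_k-p_k|\le C\varepsilon_k\max\{|x|^{2-\alpha},|x|^{2+\alpha}\}\qquad\text{in }B_{1/s_k}.\tag{11}$$

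*Normalisation.* By (10), $D^2p_k\ge-C\varepsilon_kI$. Rotate so that $p_k=\sum_i a_i^kx_i^2$. Along a subsequence, each $a_i^k/\varepsilon_k$ either stays bounded or tends to $+\infty$. Let $L$ be spanned by the directions of the first kind. Since $F_k(D^2p_k)=1$ and $\varepsilon_k\to0$, we have $L\ne\mathbb R^n$.

Let $\bar p_k\ge0$ be $p_k$ with the terms of the first kind deleted. Then (11) holds with $\bar p_k$ in place of $p_k$; in the rest of this step, constants may depend on the sequence. Set
$$v_k=\frac{U_k-\bar p_k}{\varepsilon_k},\qquad G_k(X)=\frac{F_k(D^2\bar p_k+\varepsilon_kX)-1}{\varepsilon_k}.$$
The $G_k$ are admissible and $G_k(0)$ is bounded, so we may assume $G_k\to G$. We have $G_k(D^2v_k)\le0$, with equality off $K_k$. On each fixed ball:

* $v_k$ is bounded, and $\partial_{ee}v_k\ge-o(1)$ for unit $e\in L$;
* $v_k\ge-o(1)$ on $L$, and $v_k\le o(1)$ on $K_k$;
* $\bar p_k\le C\varepsilon_k$ on $K_k$.

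Along a subsequence, $K_k$ converges in the sense of Kuratowski to a closed, possibly empty, set $Z$. The last property gives $Z\subset L$. By (EK), we may assume $v_k\to v$ in $C^2_{\rm loc}(\mathbb R^n\setminus Z)$. Put $v=0$ on $Z$.

*Uniform convergence.* Fix $y\in Z$ and a small $r>0$. Inequality (5) holds for $v_k$ up to $o(1)$. Using it with $t=r$, together with (11), gives
$$v_k\ge-Cr^{1-\alpha}-o(1)\qquad\text{in }B_r(y).$$
For large $k$, the ball $B_{r/2}(y)$ contains a point of $K_k$, where $v_k\le o(1)$. So the first part of (H) bounds the $L^{p_0}$-average of $v_k^+$ on $B_{3r/4}(y)$ by $Cr^{1-\alpha}+o(1)$.

For suitable $\eta_k\to0$, the function $(v_k-\eta_k)^+$ vanishes on $K_k\cap B_r(y)$. It therefore satisfies $\mathcal M^+\big(D^2(v_k-\eta_k)^+\big)\ge-C$ in $B_r(y)$. The second part of (H) now gives
$$\limsup_{k\to\infty}\ \sup_{B_{r/2}(y)}|v_k|\le Cr^{1-\alpha}.$$
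Hence $v$ is continuous and $v_k\to v$ locally uniformly in $\mathbb R^n$.

*Contradiction.* The limit $v$ satisfies the hypotheses of Lemma 6.1, so $G(D^2v)=0$ in $\mathbb R^n$. By (11), (EK) and $\alpha<\alpha_0$, it is a quadratic form. Choose $t_k\to0$ with $G_k(D^2v+2t_kI)=0$. Then $\bar p_k+\varepsilon_k(v+t_k|x|^2)$ is a competitor for $\mathcal E(s_k)$. So $\varepsilon_k\le\varepsilon_k(\|v_k-v\|+|t_k|)=o(\varepsilon_k)$, which is absurd.

### Step 2. There is a quadratic form $p$ with $F(D^2p)=1$ and $\|u_r-p\|\le C\omega(r)$

The function $\omega$ need not be summable over dyadic scales. As in [SY1], we bound the change of the approximating polynomial by the gain in convexity.

Let $\rho\le1/4$ be a universal constant, fixed below. Put $r_k=\rho^k$ and $\omega_k=\omega(r_k)$. Let $F(D^2h_k)=1$ in $B_{r_k}$ with $h_k=u$ on the boundary, and let $q_k$ be the second-order Taylor polynomial of $h_k$ at $0$. Define
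$$E_k=r_k^{-2}\sup_{B_{r_k/2}}|h_k-q_k|,\qquad \theta_k=r_k^{-2}\sup_{B_{r_k}}(u-h_k),\qquad \mu_k=r_k^{-2}\inf_{B_{r_{k+1}/2}}(u-h_k).$$
Let $p_k$ attain $\mathcal E(r_k)$. By Step 1 and comparison, $|h_k-p_k|\le C\omega_kr_k^2$. With (EK), this gives
$$0\le\mu_k\le\theta_k\le C\omega_k,\qquad E_k+|D^2q_k-D^2p_k|\le C\omega_k.\tag{12}$$

Lemma 4.2(a), applied to $u_{r_k}$ with $m=\omega_k$, gives
$$m(r_{k+1}/2)\le\omega_k(1-\mu_k/\theta_k)\le\omega_k-c\mu_k.$$
The final bound is trivial if $\theta_k=0$. By (8) and (12),
$$\omega_{k+2}\le\max\{\omega_k-c\mu_k,\ 2^{-\alpha}\omega_k\}\le\omega_k-c'\mu_k.$$
Summing,
$$\sum_{j\ge k}\mu_j\le C\omega_k.\tag{13}$$

By comparison, $h_k\le h_{k+1}\le u$ in $B_{r_{k+1}}$. Harnack's inequality for $h_{k+1}-h_k$ gives $h_{k+1}-h_k\le C\mu_kr_k^2$ in $B_{r_{k+1}/2}$. Together with (EK) for $h_k-q_k$, this yields
$$\sup_{B_{r_{k+1}/2}}|h_{k+1}-q_k|\le C(\rho^{\alpha_0}E_k+\rho^{-2}\mu_k)\,r_{k+1}^2,$$
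with $C$ independent of $\rho$. Apply (EK) to $h_{k+1}-q_k$, whose Taylor polynomial is $q_{k+1}-q_k$, and then fix $\rho$ small. We obtain
$$E_{k+1}+|D^2q_{k+1}-D^2q_k|\le\tfrac12E_k+C\mu_k .$$
Summing and using (12) and (13),
$$\sum_{j\ge k}|D^2q_{j+1}-D^2q_j|\le C\omega_k .$$
So $D^2q_k$ converges to the Hessian of a quadratic form $p$ with $F(D^2p)=1$, and $\|p_k-p\|\le C\omega_k$. Step 1 now gives $\|u_r-p\|\le C\omega(r)$.

### Step 3. The logarithmic rate

Let $d=\min\{1,\operatorname{dist}(0,K)\}$. If $d<1$, choose $y\in\partial K$ with $|y|=d$. Put $\ell(r)=(1+|\log r|)^{-1/b}$, with $b$ as in Lemma 4.2. Note that $(r/s)^\alpha\ell(s)\le C\ell(r)$ for $r\le s\le1$.

Let $d\le r<1$. Then $B_r\subset B_{2r}(y)$, so Corollary 4.3 gives $m(r)\le C\ell(r)$. Hence $\omega(r)\le C\ell(r)$ for $d\le r\le1$.

Let $r<d$. Then $F(D^2u)=1$ in $B_d$, so $h_k=u$ for large $k$, and $p$ is the Taylor polynomial of $u$ at $0$. By (EK),
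$$\|u_r-p\|\le C(r/d)^{\alpha_0}\|u_d-p\|\le C(r/d)^{\alpha_0}\omega(d).\tag{14}$$

In both ranges $\|u_r-p\|\le C\ell(r)$. This proves (2) and uniqueness of the blow-up. If $0\in K$, then $p$ is convex by Corollary 4.1.

### Step 4. The power rate in rank one

Let $p=\frac\beta2x_n^2$, and put $v=u_r-p$. In $B_1$ we have $|v|\le C\omega(r)$, and $v_{ee}\ge-\omega(r)$ for unit $e\perp e_n$.

Let $A$ be a subgradient of $F$ at $D^2p$. Then $A:D^2v\le F(D^2u_r)-1\le0$. Write
$$A=\zeta\otimes\zeta+A',\qquad \zeta=Ae_n/\sqrt{A_{nn}}.$$
Here $0\le A'\le\Lambda I$ and $A'e_n=0$. Therefore $v_{\zeta\zeta}\le-A':D^2v\le C\omega(r)$.

We now have one-sided second derivative bounds along $e_1,\dots,e_{n-1},\zeta$, where $|\zeta|\le C$ and $\zeta\cdot e_n\ge\sqrt\lambda$. Together with the bound on $|v|$, they give $|\nabla v|\le C\omega(r)$ in $B_{1/2}$.

Let $16d\le r\le1$. Apply the rescaled Lemma 4.2(b) to $u_r$ in $B_{1/4}(y/r)$, with $m=\omega(r)$ and $N$ universal. Since $B_{1/16}\subset B_{1/8}(y/r)$, we get $m(r/16)\le(1-c)\omega(r)$. By (8),
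$$\omega(r/32)\le(1-c')\omega(r).$$
Iterating, $\omega(r)\le Cr^\kappa$ for $r\ge d$, with a universal $\kappa\le\min\{\alpha_0,1/b\}$. Step 2 and (14) then give $\|u_r-p\|\le Cr^\kappa$ for all $r\le1$.

### Step 5. Stratification

This step is the standard argument of [C2]. Let $\varpi(r)=(1+|\log r|)^{-\kappa}$, or $\varpi(r)=r^\kappa$ if $j=n-1$. For $x\in\Sigma_j$ put $J_x=u(x)+p_x(\cdot-x)$.

For nearby $x,x'\in\Sigma_j$ and $r=|x-x'|$, the estimates just proved give $|J_x-J_{x'}|\le Cr^2\varpi(r)$ on $B_r(x)$. This implies the compatibility conditions of the Whitney–Glaeser extension theorem. So locally there is $\Psi\in C^{2,\varpi}$ with $\nabla\Psi(x)=0$ and $D^2\Psi(x)=D^2p_x$ for $x\in\Sigma_j$.

At a point of $\Sigma_j$, some $n-j$ components of $\nabla\Psi$ have independent gradients. By the implicit function theorem, their common zero set is locally a $j$-dimensional $C^{1,\varpi}$ manifold, and it contains $\Sigma_j$. This completes the proof of Theorem 3. ∎
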